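# A short proof that many non-Galois cubic fields have $\zeta_K(\frac12)<0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shankar, Södergren and Templier proved that infinitely many non-Galois cubic fields, subject to any finite set of local conditions, have $\zeta_K(\frac12)<0$. We give a short proof of their theorem in a stronger quantitative form. The main device is a test function in the approximate functional equation that is built from the orders of $K$. It removes the sieve to maximal orders, and it gives an unconditional asymptotic formula for their smoothed first moment.

## 1. Introduction

For a cubic field $K$ of discriminant $\Delta_K$, write
$$L(s,K)=\zeta_K(s)/\zeta(s)=\sum_{n\ge1}\lambda_K(n)n^{-s}.$$
Since $\zeta(\frac12)<0$, we have $\zeta_K(\frac12)<0$ exactly when $L(\frac12,K)>0$.

A *finite set of local specifications* $\Sigma$ prescribes a nonempty set of allowed étale cubic algebras at each of finitely many places of $\mathbb Q$. Let $\mathcal F_\Sigma$ be the set of isomorphism classes of cubic fields satisfying these conditions. Put
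$$N_\Sigma(X)=\#\{K\in\mathcal F_\Sigma \text{ non-Galois}:\ |\Delta_K|<X,\ \zeta_K(\tfrac12)<0\}.$$

### Previous results

The main theorem of Shankar, Södergren and Templier [SST, Theorems 1–3] is that $N_\Sigma(X)\to\infty$, and more precisely that
$$\liminf_{X\to\infty}\frac{\log N_\Sigma(X)}{\log X}\ge\frac2{3-4\delta}=\frac{64}{95},\qquad 
\limsup_{X\to\infty}\frac{\log N_\Sigma(X)}{\log X}\ge\frac34+\delta=\frac{97}{128}.\tag{1}$$
Here $\delta=\frac1{128}$ is the exponent they take from Blomer and Khan [BK] in the subconvexity bound $L(\frac12,K)\ll|\Delta_K|^{1/4-\delta+\varepsilon}$. They obtain an asymptotic formula for the smoothed first moment only conditionally, assuming either $\delta>\frac1{12}$ or that all the central values are nonnegative [SST, Theorem 9.1].

I know of no other unconditional proof of (1). Under GRH, Ahlquist [Ah] has recently shown that at least $75\%$ of the central values are nonzero.

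### New results

**Theorem 1.** *For every $\Sigma$ and every $\varepsilon>0$, we have $N_\Sigma(X)\ge X^{9/11-\varepsilon}$ for all sufficiently large $X$.*

Since $\frac9{11}=0.818\ldots>\frac{97}{128}$, this contains both inequalities in (1). We deduce it from the following formula. Write $\widetilde\Psi(w)=\int_0^\infty\Psi(t)t^{w-1}dt$.

**Theorem 2.** *Suppose that $\Sigma$ requires some prime to be inert. There are constants $C>0$ and $C'\in\mathbb R$, depending only on $\Sigma$, such that for $\Psi\in C_c^\infty(0,\infty)$ and $X\ge1$,*
$$\sum_{K\in\mathcal F_\Sigma}L(\tfrac12,K)\,\Psi\Big(\frac{|\Delta_K|}X\Big)=CX\big(\widetilde\Psi(1)\log X+\widetilde\Psi'(1)\big)+C'X\widetilde\Psi(1)+O_{\Sigma,\Psi,\varepsilon}\big(X^{11/12+\varepsilon}\big).$$

The smoothing and the inert prime are as in [SST, Theorem 4]. The error term there also contains an uncontrolled sum of central values.

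### The idea

Sums over all cubic *orders* can be evaluated with Shintani zeta functions. To pass to fields, [SST] sieve out the nonmaximal orders. This requires an unbalanced approximate functional equation for orders, three ranges for the sieve variable, a second sieve in the middle range, and a final dichotomy.

Instead, let $A_K(s)=\sum_R[\mathcal O_K:R]^{-s}$ count the orders of $K$. The approximate functional equation allows any even test function $G(u)$ with $G(0)=1$. When $L(\frac12,K)$ is weighted by $|\Delta_K|^{-w}$, we choose
$$G(u)=\frac{A_K(2w-u)\,A_K(2w+u)}{A_K(2w)^2}.\tag{2}$$
The factor $A_K(2w-u)$ turns the sum over fields into a sum over orders. The other factors are evaluated far to the right, where they are harmless. Two contour shifts then prove Theorem 2.

None of the four steps listed above is needed. We use no subconvexity bound and no result of [SST].

Several ideas are borrowed. The inert prime and the use of the extra cancellation in $\widehat\lambda$ (Lemma 3) come from [SST]. Correction factors that respect a functional equation are familiar from multiple Dirichlet series [DGH]. Lemma 5 is a relative of the switching identity of [BST]. Section 5 uses the large sieve argument of Duke and Kowalski [DK].

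## 2. Notation and standard facts

### The family

Let $p_0\ge3$ be a sufficiently large absolute constant. Let $S$ be a finite set of primes containing all $p\le p_0$ and all primes restricted by $\Sigma$.

Then $\mathcal F_\Sigma$ is a finite disjoint union of families $\mathcal F$ in which the sign of $\Delta_K$ and the algebras $K_p=K\otimes\mathbb Q_p$ for $p\in S$ are fixed. It suffices to prove Theorem 2 for one such $\mathcal F$. By hypothesis, one of the $K_p$ is the unramified cubic field over $\mathbb Q_p$.

We write $\sum'_K$ for the sum over $\mathcal F$ with weights $1/|\mathrm{Aut}\,K|$. There are $O(X^{1/2})$ cyclic cubic fields of discriminant at most $X$ [Co]. By the convexity bound $L(\frac12,K)\ll|\Delta_K|^{1/4+\varepsilon}$, inserting these weights changes the sum in Theorem 2 by $O(X^{3/4+\varepsilon})$.

### The approximate functional equation

Let $\gamma(s)=\pi^{-s}\Gamma(s/2)^2$ if $\Delta_K>0$, and $\gamma(s)=(2\pi)^{-s}\Gamma(s)$ otherwise. By Hecke, $|\Delta_K|^{s/2}\gamma(s)L(s,K)$ is entire and invariant under $s\mapsto1-s$.

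Put $g(u)=\gamma(\frac12+u)/\gamma(\frac12)$. This function is holomorphic for $\Re u>-\frac12$ and decays exponentially in vertical strips. Let $c>\frac12$, and let $G$ be even, holomorphic and bounded on $|\Re u|\le c$, with $G(0)=1$. Moving the contour to $\Re u=-c$ shows, for each integer $k\ge1$, that
$$L(\tfrac12,K)^k=2\int_{(c)}\Big(L(\tfrac12+u,K)\,g(u)\,|\Delta_K|^{u/2}\Big)^kG(u)\,\frac{du}{2\pi i\,u}.\tag{3}$$

### Types and orders

A cubic ring $R$ has *type* $\tau_p(R)=(111),(12),(3),(1^21)$ or $(1^3)$ at $p$ according as $R/pR$ is
$$\mathbb F_p^3,\qquad \mathbb F_p\times\mathbb F_{p^2},\qquad \mathbb F_{p^3},\qquad \mathbb F_p\times\mathbb F_p[t]/(t^2),\qquad\text{or local but not a field.}$$
For a maximal order this is the splitting type of $p$. Let $\mathcal T$ be the set of five types, and let $\|\cdot\|$ be the sup norm of functions on $\mathcal T$.

If the splitting type $\tau$ has residue degrees $n_1,\dots,n_r$, put
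$$L_\tau(x)=\frac{1-x}{\prod_i(1-x^{n_i})}=1+\lambda(\tau)x+\lambda_2(\tau)x^2+\cdots,\qquad 
A_\tau(y)=\frac{\prod_i(1+y^{n_i})}{(1-y^2)(1-py^3)}.$$
The Euler factor of $L(s,K)$ at a prime $p$ of type $\tau$ is $L_\tau(p^{-s})$. Let $e(\tau)$ be the number of factors $\mathbb Z_p$ in a maximal $\mathbb Z_p$-order of type $\tau$. The values are as follows.

| $\tau$ | $(111)$ | $(12)$ | $(3)$ | $(1^21)$ | $(1^3)$ |
|---|---|---|---|---|---|
| $\lambda$ | 2 | 0 | −1 | 1 | 0 |
| $\lambda_2$ | 3 | 1 | 0 | 1 | 0 |
| $e$ | 3 | 1 | 0 | 1 | 0 |

**Fact A** (Datskovsky–Wright [DW]). *If $\mathcal O$ is a maximal cubic $\mathbb Z_p$-order of type $\tau$, then $\sum_R y^{v_p[\mathcal O:R]}=A_\tau(y)$, where $R$ runs over the orders in $\mathcal O$.*

For $|y|\le p^{-2/3}$, the function $A_\tau$ has no zeros or poles, and
$$A_\tau(y)=1+(1+\lambda(\tau))y+O(|y|^2+p|y|^3)=1+O(|y|).\tag{4}$$
From now on $A_K$ counts only the orders of index prime to $S$:
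$$A_K(s)=\prod_{p\notin S}A_{\tau_p(\mathcal O_K)}(p^{-s}).$$
By (4), both $A_K$ and $1/A_K$ are holomorphic and bounded on $\Re s\ge2$, uniformly in $K$.

### Shintani zeta functions

Let $V$ be the lattice of integral forms $f=f_1t_1^3+f_2t_1^2t_2+f_3t_1t_2^2+f_4t_2^3$. The group $\mathrm{GL}_2$ acts by substitution followed by division by the determinant.

The Delone–Faddeev correspondence identifies $\mathrm{GL}_2$-orbits of forms with cubic rings, over $\mathbb Z$, $\mathbb Z_p$ or $\mathbb F_p$; see [TT1, §2]. It preserves the discriminant $\Delta$ and identifies stabilizers with automorphism groups. The type of a ring at $p$ is the factorization type of $f$ modulo $p$, with the zero form counted as $(1^3)$. Thus functions on $\mathcal T$ may be viewed as $\mathrm{GL}_2(\mathbb F_p)$-invariant functions on $V/pV$.

The dual lattice is $V^*=\{h\in V:3\mid h_2,\ 3\mid h_3\}$, with the pairing
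$$[f,h]=f_4h_1-\tfrac13f_3h_2+\tfrac13f_2h_3-f_1h_4.$$
It satisfies $[\sigma f,\sigma h]=\det(\sigma)[f,h]$ for $\sigma\in\mathrm{GL}_2$. For a $\mathrm{GL}_2(\mathbb Z/N)$-invariant function $\Phi$ on $V/NV$, put
$$\widehat\Phi(h)=\frac1{N^4}\sum_{f\bmod N}\Phi(f)e^{2\pi i[f,h]/N},\qquad 
\xi^\pm(v,\Phi)=\sum_{\substack{f\in \mathrm{GL}_2(\mathbb Z)\backslash V\\ \pm\Delta(f)>0}}\frac{\Phi(f)\,|\Delta(f)|^{-v}}{|\mathrm{Stab}\,f|}.$$
Define $\xi^{*\pm}(v,\widehat\Phi)$ by the same formula, summing over $V^*$.

**Fact B** (Shintani [Sh], F. Sato [Sa]; see [TT1, Theorems 1.2 and 4.3]). *These series converge absolutely for $\Re v>1$. The functions $(v-1)(v-\frac56)\xi^\pm(v,\Phi)$ are entire of finite order, and*
$$\begin{pmatrix}\xi^+(1-s,\Phi)\\ \xi^-(1-s,\Phi)\end{pmatrix}=N^{4s}\,\frac{3^{6s-2}}{2\pi^{4s}}\,\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}\begin{pmatrix}\xi^{*+}(s,\widehat\Phi)\\ \xi^{*-}(s,\widehat\Phi)\end{pmatrix}.$$

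**Fact C** (the Davenport–Heilbronn uniformity estimate; see [TT2, Lemma 3.4]). *For squarefree $d$, the number of cubic rings with $0<|\Delta|\le Y$ and $d^2\mid\Delta$ is $O_\varepsilon(d^{-2+\varepsilon}Y)$.*

In particular, there are $O(Y)$ cubic fields with $|\Delta_K|\le Y$.

Let $m$ be squarefree and prime to $S$, and let $\psi=(\psi_p)_{p\mid m}$ be functions on $\mathcal T$. Define
$$\xi(v;\psi)={\sum_K}'\ \sum_{R\subset\mathcal O_K}|\Delta(R)|^{-v}\prod_{p\mid m}\psi_p(\tau_p(R)),$$
where $R$ runs over the orders of index prime to $S$.

This is a Shintani zeta function. Indeed, for $p\in S$ the condition $R\otimes\mathbb Z_p\cong\mathcal O_{K_p}$ defines a compact open orbit in $V\otimes\mathbb Z_p$. Together these conditions are detected by an invariant characteristic function $\Phi_S$ to a fixed modulus $N_S$. The inert prime excludes reducible forms. By the orbit-stabilizer theorem,
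$$\xi(v;\psi)=\xi^\pm\Big(v,\ \Phi_S\prod_{p\mid m}\psi_p\Big),\qquad N=N_Sm.$$

**Fact D** (the residue formulas; [DW], [TT1, §8]). *For $\kappa\in\{1,\frac56\}$,*
$$\operatorname*{Res}_{v=\kappa}\xi(v;\psi)=r_\kappa\prod_{p\mid m}\mathbb E_{p,\kappa}(\psi_p).$$
*Here $r_\kappa$ depends only on $\mathcal F$, and $r_1>0$. Each $\mathbb E_{p,\kappa}$ is the expectation for a probability measure on $\mathcal T$. The masses of $(111),(12),(3)$ are*
$$(1-p^{-1})(1-p^{-2})\cdot\Big(\frac16,\ \frac12,\ \frac13\Big)\qquad\text{if }\kappa=1,$$
$$(1-p^{-1})(1-p^{-1/3})\cdot\Big(\frac{(1+p^{-1/3})^3}6,\ \frac{(1+p^{-1/3})(1+p^{-2/3})}2,\ \frac{1+p^{-1}}3\Big)\qquad\text{if }\kappa=\tfrac56 .$$

The general formula at $v=1$ has a second term, coming from reducible forms. It vanishes here because of the inert prime. We need only three consequences of these masses:
$$\mathbb E_{p,1}(\lambda)\ll p^{-1},\qquad \mathbb E_{p,1}(\lambda_2)=1+O(p^{-1}),\qquad \mathbb E_{p,5/6}(\lambda)\ll p^{-1/3}.\tag{5}$$

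## 3. Three lemmas

The first lemma also follows from exact formulas of Mori and of Taniguchi and Thorne; see [TT1, §6] and [TT3].

**Lemma 3.** *Let $p>3$, and let $\eta:\mathcal T\to\mathbb C$ satisfy $\|\eta\|\le1$. For $h\in V^*$, put $W_p(h)=p^2$ if $p^2\mid\Delta(h)$, and $W_p(h)=1$ otherwise. The Fourier transforms modulo $p$ satisfy*
$$\widehat\lambda(h)\ll p^{-3}W_p(h),\qquad \widehat\eta(h)\ll p^{-2}W_p(h).$$

*Proof.* If $h$ has type $(1^3)$, then after a change of variables $p$ divides $h_2,h_3,h_4$, and so $p^2\mid\Delta(h)$.

On $V/pV$ we have
$$\lambda(f)=\sum_{P\in\mathbb P^1(\mathbb F_p)}\mathbf 1_{f(P)=0}\ -\ 1\ -\ p\,\mathbf 1_{f=0}.$$
The annihilator of the hyperplane $f(P)=0$ is the line of forms with a triple root at $P$. Hence $\widehat\lambda(h)=p^{-1}-p^{-3}$ if $h$ has type $(1^3)$, and $\widehat\lambda(h)=-p^{-3}$ otherwise.

For $\widehat\eta$, the trivial bound $1$ suffices on type $(1^3)$. Since $\eta$ is invariant under $\mathrm{GL}_2(\mathbb F_p)$, which includes the scalars, so is $\widehat\eta$. Parseval's identity gives $\sum_{h\bmod p}|\widehat\eta(h)|^2\le1$. Each of the three nonsingular orbits has $\gg p^4$ elements, so $\widehat\eta\ll p^{-2}$ on them.

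For the remaining orbit take $h=3t_1t_2^2$, so that $[f,h]=f_2$. The substitution $t_1\mapsto t_1+t_2$ fixes $f_1$ and adds $3f_1$ to $f_2$. Hence the forms with a given $f_1\ne0$ contribute $0$. By scaling invariance, the forms with $f_1=0$ contribute
$$p^{-4}\sum_{f_3,f_4}\big(\eta(0,0,f_3,f_4)-\eta(0,1,f_3,f_4)\big)\ll p^{-2}.\qquad\blacksquare$$

The second lemma is the convexity bound for $\xi$.

**Lemma 4.** *Suppose that $\psi_p=\alpha_p+\beta_p\lambda+\eta_p$ for $p\mid m$, with $\alpha_p,\beta_p\in\mathbb C$ and $\eta_p:\mathcal T\to\mathbb C$. For $\frac13\le\Re v\le2$,*
$$(v-1)(v-\tfrac56)\,\xi(v;\psi)\ll_{\mathcal F,\varepsilon}(1+|v|)^5\,m^\varepsilon\prod_{p\mid m}\Big(|\alpha_p|+p^{2/3}|\beta_p|+p^{4/3}\|\eta_p\|\Big).$$

*Proof.* The function $\xi$ is linear in each $\psi_p$, and primes with $\psi_p=1$ may be dropped. So we may assume that $m=m_1m_2$, with $\psi_p=\lambda$ for $p\mid m_1$ and $\|\psi_p\|\le1$ for $p\mid m_2$. Put $Q=m_1m_2^2$. We must prove the bound $(1+|v|)^5Q^{2/3+\varepsilon}$.

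Fix a small $\theta>0$. For $\Re v\ge1+\theta$, absolute convergence gives $\xi(v;\psi)\ll Q^\theta$. On $\Re v=-\theta$, apply Fact B and Stirling's formula. The Fourier transform factors by the Chinese remainder theorem, so Lemma 3 gives
$$\xi(v;\psi)\ll(1+|v|)^3\,\frac{m^{4+5\theta}}{m_1^3m_2^2}\ \sum_{d\mid m}d^2\sum_{\substack{h\in\mathrm{GL}_2(\mathbb Z)\backslash V^*\\ d^2\mid\Delta(h)\ne0}}|\Delta(h)|^{-1-\theta}.$$
Since $V^*\subset V$, Fact C and partial summation bound the inner sum by $O(d^{-2+\theta})$. Thus $\xi(v;\psi)\ll(1+|v|)^3Q^{1+7\theta}$ on this line.

Now apply the Phragmén–Lindelöf principle to $(v-1)(v-\frac56)(v+2)^{-5}\xi(v;\psi)$. It is $O(Q^{2/3+O(\theta)})$ for $\frac13\le\Re v\le2$. $\blacksquare$

The third lemma lets us replace a function of the type of $\mathcal O_K$ by a function of the types of its suborders.

**Lemma 5.** *Let $p>p_0$ and $|y|\le p^{-2/3}$. There is an invertible linear operator $M_y$ on functions $\mathcal T\to\mathbb C$, holomorphic in $y$, such that*
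$$\sum_{R\subset\mathcal O}\psi(\tau_p(R))\,y^{v_p[\mathcal O:R]}=A_\tau(y)\,(M_y\psi)(\tau)$$
*for every maximal cubic $\mathbb Z_p$-order $\mathcal O$ of type $\tau$. For every $T:\mathcal T\to\mathbb C$,*
$$M_y^{-1}T=T+O\big(|y|\,\|T-1\|\big).\tag{6}$$

*Proof.* A proper suborder has discriminant divisible by $p$, so its type is $(1^21)$ or $(1^3)$.

By lifting idempotents, the proper suborders of type $(1^21)$ are exactly the rings $\mathbb Z_p\times(\mathbb Z_p+p^k\mathcal O')$. Here $k\ge1$, and $\mathcal O=\mathbb Z_p\times\mathcal O'$ is one of $e(\tau)$ decompositions. These rings are distinct, and have index $p^k$. Their generating function is therefore $B_\tau=e(\tau)y/(1-y)$.

By Fact A, the sum in the lemma equals
$$\psi(\tau)+B_\tau\,\psi(1^21)+\big(A_\tau(y)-1-B_\tau\big)\,\psi(1^3).$$
Dividing by $A_\tau(y)$ defines $M_y$. Clearly $M_y1=1$, and (4) gives $M_y=I+O(|y|)$ with an absolute constant. As $p_0$ is large, $M_y$ is invertible and $M_y^{-1}=I+O(|y|)$. Finally, $M_y^{-1}T-T=(M_y^{-1}-I)(T-1)$. $\blacksquare$

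## 4. Proof of Theorem 2

Fix $0<\varepsilon<\frac1{10}$ and put $c=\frac76+\varepsilon$.

**Step 1: the test function.** By Mellin inversion,
$$\mathcal M:={\sum_K}'L(\tfrac12,K)\Psi\Big(\frac{|\Delta_K|}X\Big)=\int_{(2+c/2)}\widetilde\Psi(w)X^w\,{\sum_K}'L(\tfrac12,K)|\Delta_K|^{-w}\,\frac{dw}{2\pi i}.$$
For $w$ on this line, the function $G$ in (2) is even, holomorphic and bounded on $|\Re u|\le c$, and $G(0)=1$. Insert (3) with $k=1$ and substitute $w=v+u/2$. Everything converges absolutely, and we get
$$\mathcal M=2\int_{(c)}\int_{(2)}X^{v+u/2}\,\widetilde\Psi(v+\tfrac u2)\,g(u)\,Z(u,v)\,\frac{dv}{2\pi i}\,\frac{du}{2\pi i\,u},\tag{7}$$
where
$$Z(u,v)={\sum_K}'\,|\Delta_K|^{-v}A_K(2v)\cdot\frac{L(\frac12+u,K)\,A_K(2v+2u)}{A_K(2v+u)^2}.$$

**Step 2: from fields to orders.** For $p\notin S$, write
$$x=p^{-1/2-u},\qquad y=p^{-2v},\qquad z=p^{-2v-u},\qquad z'=p^{-2v-2u}.$$
Define two functions on $\mathcal T$ by
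$$T_p(\tau)=\frac{L_\tau(x)A_\tau(z')}{A_\tau(z)^2},\qquad \psi_p=M_y^{-1}T_p.$$
They are holomorphic in $(u,v)$ as long as $|x|\le p^{-1/3}$ and $|y|,|z|,|z'|\le p^{-2/3}$. These inequalities hold throughout the proof.

Suppose that $\Re u=c$ and $\Re v\ge\frac13$. Then
$$|z|\le|x|=p^{-5/3-\varepsilon},\qquad |y|\le p^{-2/3},\qquad |z'|\le p^{-3}.$$
By (4), $T_p=1+\lambda x-2(1+\lambda)z+O(p^{-3})$. Hence (6) gives
$$\psi_p-1=-2z+(x-2z)\lambda+O(p^{-7/3-\varepsilon}).\tag{8}$$

Let $L_S(s)$ be the product of the Euler factors of $L(s,K)$ at $p\in S$. It is the same for all $K\in\mathcal F$. Take $\Re v=2$. An order is determined by its localizations, so Lemma 5 gives
$$\sum_{R\subset\mathcal O_K}[\mathcal O_K:R]^{-2v}\prod_{p\notin S}\psi_p(\tau_p(R))=A_K(2v)\prod_{p\notin S}T_p(\tau_p(\mathcal O_K)),$$
where $R$ has index prime to $S$.

Multiply by $L_S(\frac12+u)|\Delta_K|^{-v}$ and sum over $K$, using $\Delta(R)=[\mathcal O_K:R]^2\Delta_K$. Then expand $\prod_p\psi_p=\sum_m\prod_{p\mid m}(\psi_p-1)$, which converges absolutely by (8). We obtain
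$$Z(u,v)=L_S(\tfrac12+u)\sum_m\xi\big(v;(\psi_p-1)_{p\mid m}\big),\tag{9}$$
where $m$ runs over the squarefree integers prime to $S$.

**Step 3: shifting $v$.** Each term of (9) is a finite linear combination of Shintani zeta functions, with coefficients holomorphic in $v$.

Apply Lemma 4 to the decomposition (8), with $\varepsilon/2$ in place of $\varepsilon$. The factor at $p$ is
$$\ll p^{-5/3-\varepsilon}+p^{2/3}p^{-5/3-\varepsilon}+p^{4/3}p^{-7/3-\varepsilon}\ll p^{-1-\varepsilon}.$$
The sum $\sum_m m^{\varepsilon/2}\prod_{p\mid m}O(p^{-1-\varepsilon})$ converges. Hence $(v-1)(v-\frac56)Z(u,v)$ extends continuously to $\frac13\le\Re v\le2$ and is holomorphic inside. It is $O((1+|v|)^5)$ there, uniformly on $\Re u=c$.

Move the inner integral in (7) to $\Re v=\frac13$. Since $\widetilde\Psi$ and $g$ decay rapidly, the new double integral is $O(X^{1/3+c/2})=O(X^{11/12+\varepsilon})$. By Fact D, each pole $\kappa\in\{1,\frac56\}$ contributes
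$$I_\kappa=2\int_{(c)}X^{\kappa+u/2}\,\widetilde\Psi(\kappa+\tfrac u2)\,g(u)\,Z_\kappa(u)\,\frac{du}{2\pi i\,u},$$
where
$$Z_\kappa(u)=r_\kappa\,L_S(\tfrac12+u)\prod_{p\notin S}\mathbb E_{p,\kappa}\big(\psi_p|_{v=\kappa}\big).$$

**Step 4: shifting $u$.** Consider the two regions
$$v=\tfrac56,\ \ \Re u\ge\tfrac16+\varepsilon\qquad\text{and}\qquad v=1,\ \ \Re u\ge-\tfrac16+\varepsilon.$$
In both, $|y|,|z|,|z'|\le p^{-5/3}$ and $|x|\le p^{-1/3-\varepsilon}$. So (4) and (6) give
$$\psi_p=1+\lambda x+\lambda_2x^2+O(|x|^3+p^{-5/3}).\tag{10}$$

In the first region $|x|\le p^{-2/3-\varepsilon}$, so (5) gives $\mathbb E_{p,5/6}(\psi_p)=1+O(p^{-1-\varepsilon})$. Thus $Z_{5/6}$ is holomorphic and bounded there. Moving to $\Re u=\frac16+\varepsilon$ gives $I_{5/6}\ll X^{11/12+\varepsilon}$.

In the second region, (5) and (10) give
$$(1-x^2)\,\mathbb E_{p,1}(\psi_p)=1+O\big(|x|p^{-1}+|x|^3+p^{-5/3}\big)=1+O(p^{-1-\varepsilon}),\tag{11}$$
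with absolute implied constants. Hence $Z_1(u)=\zeta(1+2u)H(u)$, with $H$ holomorphic and bounded.

At $u=0$ the factors (11) are real, and they are positive because $p>p_0$. Also $r_1>0$ and $L_S(\frac12)>0$. Therefore $H(0)>0$, and near $u=0$,
$$g(u)Z_1(u)=\frac Cu+\frac{C'}2+O(u),\qquad C=\tfrac12H(0)>0,\quad C'\in\mathbb R.$$

Move the integral $I_1$ to $\Re u=-\frac16+\varepsilon$. The new integral is $O(X^{11/12+\varepsilon})$. The double pole at $u=0$ contributes
$$CX\big(\widetilde\Psi(1)\log X+\widetilde\Psi'(1)\big)+C'X\widetilde\Psi(1).$$
This proves Theorem 2. $\blacksquare$

## 5. Proof of Theorem 1

Choose two primes not restricted by $\Sigma$. Require one to be inert and the other to have type $(12)$. This only shrinks the family, and it excludes Galois fields.

Apply Theorem 2 with a nonzero $\Psi\ge0$ supported in $(\frac12,1)$, and discard the terms with $L(\frac12,K)\le0$. For all large $X$,
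$$\sum_{\substack{K\in\mathcal F_\Sigma\text{ non-Galois},\ |\Delta_K|<X\\ L(1/2,K)>0}}L(\tfrac12,K)\gg X\log X.\tag{12}$$

Any bound $L(\frac12,K)\ll|\Delta_K|^{1/4-\delta+\varepsilon}$ now gives $N_\Sigma(X)\gg X^{3/4+\delta-\varepsilon}$. So (1) is already proved, with the same subconvexity input as in [SST]. The next proposition removes that input and improves the exponent.

**Proposition 6.** *Let $\mathcal K$ be the set of non-Galois cubic fields with $|\Delta_K|<X$. Then*
$$\sum_{K\in\mathcal K}L(\tfrac12,K)^{12}\ll_\varepsilon X^{3+\varepsilon}.$$

Granting this, Hölder's inequality and (12) give $X\ll N_\Sigma(X)^{11/12}X^{1/4+\varepsilon}$, which is Theorem 1.

*Proof of Proposition 6.* Put $N=X^{3+\varepsilon}$. We first prove that, for any complex numbers $c_n$,
$$\sum_{K\in\mathcal K}\Big|\sum_{n\le N}c_n\lambda_K(n)\Big|^2\ll X^{3+O(\varepsilon)}\sum_{n\le N}|c_n|^2.\tag{13}$$

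We have $L(s,K)=L(s,\rho_K)$, where $\rho_K$ is the irreducible two-dimensional representation of the Galois group $S_3$. Let $\alpha_{K,1}(p),\alpha_{K,2}(p)$ be the eigenvalues of Frobenius on the inertia invariants, padded with zeros. Let $\chi_K$ be completely multiplicative, with $\chi_K(p)=\alpha_{K,1}(p)\alpha_{K,2}(p)\in\{0,\pm1\}$. Cauchy's identity gives
$$F(s):=\sum_{n,k\ge1}\frac{\lambda_K(n)\chi_K(k)\,\lambda_{K'}(n)\chi_{K'}(k)}{(nk^2)^s}=\prod_p\prod_{i,j}\big(1-\alpha_{K,i}(p)\alpha_{K',j}(p)p^{-s}\big)^{-1}.$$

The tensor product of the two spaces of inertia invariants lies in the inertia invariants of $\rho_K\otimes\rho_{K'}$. So $F(s)$ equals $L(s,\rho_K\otimes\rho_{K'})$ times at most four factors $1-\omega p^{-s}$, with $|\omega|=1$, for each $p\mid\Delta_K\Delta_{K'}$. The product of these factors is $O(X^\varepsilon)$ on $\Re s\ge0$.

Suppose that $K\ne K'$. Then $\rho_K$ and $\rho_{K'}$ are distinct, irreducible and self-dual, so their tensor product has no trivial constituent. It factors through a subgroup of $S_3\times S_3$. Such a group is supersolvable, so its irreducible representations are monomial. Hence $L(s,\rho_K\otimes\rho_{K'})$ is a product of Hecke $L$-functions of nontrivial characters, and is entire.

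By Artin's formula, its conductor is at most $\Delta_K^2\Delta_{K'}^2\le X^4$. The convexity bound therefore gives $F(\varepsilon+it)\ll X^{2+\varepsilon}(1+|t|)^2$.

Consider the real matrix $B$ with rows indexed by $K\in\mathcal K$, columns indexed by pairs $(n,k)$, and entries $\lambda_K(n)\chi_K(k)e^{-nk^2/(2N)}$. The $(K,K')$ entry of $BB^{t}$ is
$$\int_{(2)}F(s)\Gamma(s)N^s\,\frac{ds}{2\pi i}.$$
Off the diagonal this is $O(X^{2+O(\varepsilon)})$, by moving to $\Re s=\varepsilon$. On the diagonal it is $O(N^{1+\varepsilon})$, by the divisor bound.

Since $|\mathcal K|\ll X$, all absolute row sums of $BB^t$ are $O(X^{3+O(\varepsilon)})$. The same bound follows for the square of the operator norm of $B$. Applying $B$ to the vector with entries $c_ne^{n/(2N)}$ at $(n,1)$ for $n\le N$, and zeros elsewhere, proves (13).

Now write $L(s,K)^6=\sum a_K(n)n^{-s}$, so that $a_K(n)\ll n^{\varepsilon/2}$ uniformly in $K$. Use (3) with $k=6$ and $G=1$, and integrate term by term. Moving the contour far to the right shows that the terms $n>N$ contribute $O(1)$. For the other terms, move to $\Re u=\varepsilon$. This gives
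$$L(\tfrac12,K)^6\ll1+X^{3\varepsilon}\int_{\mathbb R}\Big|\sum_{n\le N}\frac{a_K(n)}{n^{1/2+\varepsilon+it}}\Big|\,e^{-|t|}\,dt.$$

Factor $n=bm$ with $b$ powerful, $m$ squarefree and $(b,m)=1$. Then $a_K(m)=6^{\omega(m)}\lambda_K(m)$, where $\omega(m)$ is the number of prime factors of $m$. So the sum over $n$ is
$$\ll\sum_{b\text{ powerful}}b^{-1/2-\varepsilon/2}\ \Big|\sum_{\substack{m\le N/b\\(m,b)=1}}\frac{\mu^2(m)\,6^{\omega(m)}\lambda_K(m)}{m^{1/2+\varepsilon+it}}\Big|.$$

The sum over $b$ converges, and so does $\sum_m36^{\omega(m)}m^{-1-2\varepsilon}$. By (13), the inner sum has $\ell^2(\mathcal K)$-norm $O(X^{3/2+O(\varepsilon)})$, uniformly in $b$ and $t$. By Minkowski's inequality, the same bound holds for $L(\frac12,K)^6$. Squaring and renaming $\varepsilon$ proves the proposition. $\blacksquare$
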